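\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}\def\Hom{\mathrm{Hom}}\def\End{\mathrm{End}}
\def\ind{\mathrm{ind}}\def\Fl{\mathrm{Fl}}\def\tdim{\operatorname{tdim}}
\def\m{\mathfrak m}\def\n{\mathfrak n}\def\fo{\mathfrak o}\def\fS{\mathfrak S}
\def\ba{\mathbf a}\def\bb{\mathbf b}\def\bc{\mathbf c}
\def\cA{\mathcal A}\def\cC{\mathcal C}\def\cE{\mathcal E}\def\cL{\mathcal L}\def\cM{\mathcal M}
\def\cO{\mathcal O}\def\cP{\mathcal P}\def\cQ{\mathcal Q}\def\cS{\mathcal S}\def\cW{\mathcal W}\def\cZ{\mathcal Z}

\title{Characters of the irreducible modulo $\ell$ representations\\ of $p$-adic $\GL_n$ and $\SL_n$}
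\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a finite extension of $\mathbb Q_p$ and $k=\overline{\mathbb F}_\ell$, with $\ell\neq p$. We express every irreducible smooth $k$-representation of $\GL_n(F)$ and of $\SL_n(F)$, in the Grothendieck group, through reductions of $\ell$-adic standard representations. There is no other condition on $n$, $p$ or $\ell$. For $\GL_n(F)$, the multiplicities are the dimensions of the stalks of parity sheaves on nilpotent representations of cyclic quivers. For $\SL_n(F)$, they are the dimensions of pieces of these stalks, cut out by an automorphism of the quiver and by the cohomological degree modulo a power of $\ell$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}
Let $F$ be a finite extension of $\mathbb Q_p$, with uniformiser $\varpi$ and residue field of cardinality $q$. Let $\ell\ne p$ be a prime and $k=\overline{\mathbb F}_\ell$. We put $G=\GL_n(F)$, $G'=\SL_n(F)$ and $\nu=|\det|$. All representations are smooth. An $\ell$-adic representation has coefficients in an algebraic closure $\bar K$ of $\mathrm{Frac}\,W(k)$, and $r_\ell$ denotes semisimplified reduction modulo $\ell$.

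The irreducible $k$-representations of $G$ were classified by Vign\'eras \cite{V1} and by M\'inguez and S\'echerre \cite{MS}. For $G'$, Cui \cite{Cu1} constructed the cuspidal $k$-representations from types and proved that supercuspidal support is unique. She later studied the blocks \cite{Cu2,Cu3}. These results do not give the characters of the irreducible representations. For this one needs the multiplicities of irreducible representations in standard ones.

In characteristic $0$, these multiplicities are given for $G$ by Zelevinsky's $p$-adic Kazhdan--Lusztig hypothesis \cite{Ze}, which follows from work of Ginzburg \cite{CG}; see also \cite{So}. In characteristic $\ell$, the closest results known to us are the following.
\begin{itemize}
\item Vign\'eras \cite{V3} related the unipotent block of $G$ to an affine Schur algebra. Miemietz and Stroppel \cite{MiSt} identified its completions with those of the quiver Schur algebras of Stroppel and Webster \cite{SW}. They remarked that the resulting grading had no interpretation for the $p$-adic group.
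\item Maksimau \cite{Ma} and Williamson \cite{Wi} related quiver Hecke algebras in positive characteristic to the parity sheaves of Juteau, Mautner and Williamson \cite{JMW}.
\item For $G'$, the case $n=2$ is treated in \cite{CLL,HV}. Restriction from $\GL_n$ to $\SL_n$ over a finite field was described by Kleshchev and Tiep \cite{KT}.
\end{itemize}

In this article we solve the multiplicity problem for both $G$ and $G'$. The main difficulty for $G'$ arises when $\ell$ divides $n$. A character of $F^\times$ of $\ell$-power order is trivial modulo $\ell$, but an irreducible $k$-representation of $G$ can still decompose on the corresponding subgroup. Twisting by $k$-characters cannot separate the constituents.

\subsection{Main results}
Let $\cC$ be the set of classes of irreducible supercuspidal $k$-representations of all the groups $\GL_m(F)$. A \emph{segment} $\Delta=[\rho,l]$ is a sequence $\rho,\rho\nu,\dots,\rho\nu^{l-1}$ in $\cC$. A \emph{multisegment} $\m$ is a finite multiset of segments, and its \emph{support} $d\in\mathbb N\cC$ is the sum of all their terms. Let $\ba(\m)=(a_1,a_2,\dots)$, where $a_j\in\mathbb N\cC$ is the sum of the $j$-th terms of the segments. Let $\lambda(\m)$ be the sequence of the degrees of the $a_j$.

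Let $\bar U\subset G$ be the lower unipotent subgroup, and fix a non-trivial character $\psi$ of $F$. For a composition $\lambda$ of $n$, let $\psi_\lambda$ be the character of $\bar U$ given by $\psi$ on the subdiagonal entries inside the diagonal blocks, and trivial on the others. A representation $V$ of an open subgroup $H\supset G'$ \emph{has a model of type $\lambda$} if $\Hom_H(\ind_{\bar U}^H\psi_\lambda,V)\neq0$.

To a segment is attached an irreducible representation $Z(\Delta)$. The standard representation $I(\m)$ is the product of the $Z(\Delta)$, $\Delta\in\m$. It has a unique irreducible subquotient $Z(\m)$ with a model of type $\lambda(\m)$. The $Z(\m)$ are all the irreducible $k$-representations, and the $I(\m)$ form a basis of the Grothendieck group \cite{V1}, \cite[\S9]{MS}.

\begin{defn}\label{def:stalk}
Let $V=\bigoplus_{\rho\in\cC}V_\rho$ be a complex graded space of dimension $d$. Let $E_d$ be the space of endomorphisms $x$ with $xV_{\rho\nu}\subset V_\rho$, and $\GL_d=\prod\GL(V_\rho)$. The nilpotent $\GL_d$-orbits $\mathbb O_\m\ni x_\m$ are indexed by the multisegments of support $d$: a segment $[\rho,l]$ is a Jordan block of size $l$ with kernel in $V_\rho$. Let $\cE(\n)$ be the indecomposable parity sheaf with coefficients in $k$ which extends the constant sheaf in degree $0$ on $\mathbb O_\n$ to its closure. We put
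$$H(\m,\n)=\bigoplus_j\mathcal H^{2j}(\cE(\n))_{x_\m}.$$
\end{defn}

\begin{thm}\label{thm:GL}
For all multisegments $\m,\n$ with the same support, $[I(\m):Z(\n)]=\dim H(\m,\n)$.
\end{thm}

For the unipotent block, this is the formula to which \cite{V3,MiSt,Ma} lead. Our proof treats all blocks at once and is compatible with twisting, which is what the passage to $G'$ requires.

Let $\omega:F^\times\to\bar K^\times$ be a character of finite order. Write $\omega=\omega'\omega''$, with $\omega'$ of order prime to $\ell$ and $\omega''$ of $\ell$-power order. Let $\bar\omega$ be the reduction of $\omega$. Put $A=\omega(F^\times)=A'\times A''$ and $G_\omega=\ker(\omega\circ\det)$. An \emph{$\omega$-grading} of a representation $V$ of $G$ is a decomposition $V=\bigoplus_{a\in A}V_a$ with $gV_a=V_{a\,\omega(\det g)}$. Each $V_a$ is then a representation of $G_\omega$, hence of $G'$.

For $\rho\in\cC$ with an $\ell$-adic lift $\tilde\rho$, let $f(\rho)$ be the number of unramified characters fixing $\tilde\rho$. Let $t(\rho)$ be the size of the orbit of $\tilde\rho$ under $\omega''$. Neither depends on the lift (Lemma \ref{lem:sc}). We fix $\zeta_\rho\in A''$ of order $t(\rho)$ as follows. If $q\not\equiv1\bmod\ell$, then $\omega''$ is unramified and $\zeta_\rho=\omega''(\varpi)^{f(\rho)}$. If $q\equiv 1\bmod \ell$, any choice invariant under $\rho\mapsto\rho\bar\omega$ will do. In both cases $t$ and $\zeta$ are constant on each orbit $\fo$ of $\langle\nu,\bar\omega\rangle$ in $\cC$.

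\begin{defn}\label{def:div}
(1) A multisegment is \emph{$\omega$-divisible} if it is stable under $\bar\omega$ and the multiplicity of each $[\rho,l]$ is divisible by $t(\rho)$.

(2) Let $\m$ be $\omega$-divisible. An \emph{adapted lift} of $\m$ is an $\omega$-stable $\ell$-adic multisegment obtained by lifting each $[\rho,l]$ to some $[\tilde\rho,l]$, such that the lines $\tilde\rho\nu^{\mathbb Z}$ are pairwise distinct and $\tilde\rho$ has the same stabiliser in $\langle\omega'\rangle$ as $\rho$. Adapted lifts exist, by Lemma \ref{lem:sc}. The standard representation $\tilde I_\omega(\m)$ of an adapted lift is irreducible and $\omega$-stable, hence admits an $\omega$-grading. We normalise it so that $\tilde I_\omega(\m)_1$ has a model of type $\lambda(\m)$. An $\omega$-grading of $Z(\m)$ is normalised in the same way.

(3) Let $\m,\n$ be $\omega$-divisible of support $d$. Let $\sigma$ be the automorphism of $V$ which sends the $i$-th Jordan block of $x_\m$ of type $\Delta$ identically to the $i$-th block of type $\Delta\bar\omega$. The sheaf $\cE(\n)$ has a $\sigma$-equivariant structure which is the natural one on $\mathbb O_\n$. It is also an external product over the orbits $\fo$, so $H(\m,\n)$ has a multidegree $(2j_\fo)_\fo$. An eigenvector of $\sigma^*$ with eigenvalue the reduction of $a'\in A'$, and of multidegree $(2j_\fo)$, is given the degree
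$$a'\prod_\fo\zeta_\fo^{\,j_\fo}\in A.$$
This defines $H(\m,\n)=\bigoplus_{a\in A}H(\m,\n)_a$. We put $P^\omega_{\m\n}=\sum_a a\dim H(\m,\n)_a$.
\end{defn}

The matrix $P^\omega$ is indexed by the $\omega$-divisible multisegments of support $d$. It is unitriangular for the closure order. Every irreducible $k$-representation of $G'$ occurs in the restriction of some $Z(\n)$ \cite[\S3.1.6]{Cu1}, so the following theorem covers all of them.

\begin{thm}\label{thm:SL}
\begin{enumerate}
\item $Z(\n)$ admits an $\omega$-grading if and only if $\n$ is $\omega$-divisible. These $\omega$ form a finite group $X(\n)$. The restriction of $Z(\n)$ to $G'$ is a sum of $|X(\n)|$ distinct $G$-conjugate irreducible representations. Exactly one of them, $Z(\n)^\flat$, has a model of type $\lambda(\n)$ as a representation of $F^\times G'$.
\item If $\m,\n$ are $\omega$-divisible with the same support, then for all $a\in A$, as representations of $G_\omega$,
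$$\big[\,r_\ell\,\tilde I_\omega(\m)_a:Z(\n)_1\,\big]=\dim H(\m,\n)_a.$$
\item In the Grothendieck group of $G'$, tensored with $\bar K$, we have for every $\n$
$$[Z(\n)^\flat]=\frac1{|X(\n)|}\sum_{\omega\in X(\n)}\ \sum_{\m}\,\big((P^\omega)^{-1}\big)_{\n\m}\sum_{a\in\omega(F^\times)}a\,\big[r_\ell\,\tilde I_\omega(\m)_a\big].$$
\end{enumerate}
\end{thm}

Part (1) is the analogue of the result of \cite{KT}, and we need it to state the other two. Part (3) computes the Brauer character of every irreducible $k$-representation of $G'$ from characters in characteristic $0$. Part (2) gives a $p$-adic meaning to the grading of \cite{MiSt}: modulo a power of $\ell$, it records how the composition factors are distributed after restriction to $G'$.

The multiplicities depend only on $\ell$ and on the combinatorial data above. For fixed $n$, only finitely many varieties $E_d$ occur. Hence for large $\ell$ the stalks are those of intersection complexes, which are given by affine Kazhdan--Lusztig polynomials \cite{JMW,Lu}. For general $\ell$ the two kinds of stalks differ \cite{Wi}.

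\begin{ex}
(1) Let $n=2$, $\ell=2$ and $\n=2[1,1]$. Then $X(\n)$ consists of the four characters of order at most $2$, and we recover the four cuspidal constituents found in \cite{CLL,HV}.

(2) Let $\ell=5$, let $q$ have order $4$ modulo $5$, and let $\omega$ be unramified of order $5$. Take $n=20$, $\m=10[1,1]+10[\nu,1]$ and $\n=5[1,2]+5[1,1]+5[\nu,1]$. The closure of $\mathbb O_\n$ consists of the $10\times10$ matrices of rank at most $5$. It has a small resolution, which gives $H(\m,\n)=H^*(\mathrm{Gr}(5,10),k)$. Thus $Z(\n)$ occurs $252$ times in $I(\m)$. Its five constituents for $\SL_{20}(F)$ occur in $r_\ell\,\tilde I_\omega(\m)_1$ with multiplicities $52,50,50,50,50$.
\end{ex}

Section \ref{sec:prel} contains preliminaries. In Section \ref{sec:geom} we prove the analogue of Theorem \ref{thm:SL} for quiver Schur algebras. These act on polynomials in variables $y$, and twisting by $\omega''$ becomes the infinitesimal substitution $1+y\mapsto z(1+y)$. The key point is that this substitution differs from the scaling $y\mapsto zy$ by a translation, which is unipotent and does not change characters. In Section \ref{sec:whit} we make the quiver Schur algebra act on degenerate Whittaker models, without using types. Section \ref{sec:mult} concludes. Sections \ref{sec:geom} and \ref{sec:whit} both use a generation theorem, proved in the appendix.

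\section{Preliminaries}\label{sec:prel}
We fix $\omega$. We denote by $\cO$ the ring of integers of a finite extension $K$ of $\mathrm{Frac}\,W(k)$ which contains $\sqrt q$ and $A$, and we enlarge it when needed. Induction and Jacquet functors are normalised.

\subsection{Gradings}
An $A$-grading of a $k$-vector space is an action of the group scheme $\mathrm{Spec}\,k[A]$. Equivalently, it is an $A''$-grading together with a compatible automorphism of order dividing $|A'|$. The shift $N\langle b\rangle$ is defined by $N\langle b\rangle_{ab}=N_a$. For a graded space of finite dimension we put
$$\tdim N=\sum_{a\in A}a\dim N_a\in\bar K.$$
We have $\tdim N\langle b\rangle=b\tdim N$. So $\tdim N=0$ if $N\cong N\langle b\rangle$ for some $b\neq1$.

\begin{lem}\label{lem:gr}
Let $N$ be a simple object among finite-dimensional graded modules over an $A$-graded $k$-algebra, or among $\omega$-graded $k$-representations of $G$. Then either $N$ is simple as an ungraded object and its grading is unique up to shift, or $N\cong N\langle b\rangle$ for some $b\neq1$.
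\end{lem}
\begin{proof}
Suppose that there is no such $b$. For a module, the endomorphism ring is then $k$, and the graded density theorem shows that the algebra surjects onto $\End_k(N)$. For a representation, the conjugates of the irreducible representation $N_1$ are pairwise distinct, so $N=\ind_{G_\omega}^GN_1$ is irreducible. The space of ungraded morphisms between two gradings of a simple object is a graded line. This gives uniqueness.
\end{proof}

\subsection{Lifts of supercuspidal representations}
Let $\cW_F$ be the Weil group, and $I^{(\ell)}$ the kernel of the map from inertia to $\mathbb Z_\ell$. By \cite{V2}, the set $\cC$ is in bijection with the irreducible $k$-representations of $\cW_F$, compatibly with twisting and with reduction, and all of them lift. By Clifford theory (see \cite[\S2.4.4]{CHT}), the parameter of $\rho$ is $\ind_{\cW_E}^{\cW_F}\tau$, where $\tau|_{I^{(\ell)}}$ is irreducible with stabiliser $\cW_E$. Every lift has the form $\ind_{\cW_E}^{\cW_F}\tilde\tau$. The $k$-characters of $\cW_E/I^{(\ell)}$ are unramified. Hence two elements of $\cC$ are unramified twists of each other if and only if their parameters share a constituent on $I^{(\ell)}$.

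\begin{lem}\label{lem:sc}
\begin{enumerate}
\item $f(\rho)$ is the residue degree of $E/F$. An unramified character $\chi$ fixes $\rho$, or a lift of $\rho$, if and only if $\chi(\varpi)^{f(\rho)}=1$.
\item $t(\rho)$ is the order of $\omega''|_{\cW_E}$.
\item If a $k$-character $\eta$ fixes $\rho$, then its Teichm\"uller lift fixes some lift of $\rho$.
\end{enumerate}
\end{lem}
\begin{proof}
Comparing isotypic components for $I^{(\ell)}$, a character trivial on $I^{(\ell)}$ fixes $\ind\,\tau$ or $\ind\,\tilde\tau$ if and only if it is trivial on $\cW_E$. This gives (1) and (2). In (3), the parameter is induced from $\ker\eta$. We lift the inducing representation and induce.
\end{proof}

Let $o(\rho)$ be the size of the orbit of $\rho$ under $\bar\omega$. It is prime to $\ell$. By the lemma, $\rho$ has a lift whose orbit under $\omega$ has size $o(\rho)t(\rho)$. An $\omega$-divisible multisegment is a sum of reductions of such orbits of segments. Twisting these orbits by general unramified characters congruent to $1$ gives an adapted lift. We have $r_\ell\,\tilde I_\omega(\m)=[I(\m)]$, since $Z([\tilde\rho,l])$ reduces to $Z([\rho,l])$ \cite[\S9]{MS}.

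\subsection{Fillings}
A \emph{type} of $d$ is a sequence $\ba=(a_1,\dots,a_h)$ of non-zero elements of $\mathbb N\cC$ with sum $d$. It is \emph{$\omega$-divisible} if each $a_j$ is stable under $\bar\omega$ and $t(\rho)$ divides $a_j(\rho)$ for all $\rho$. Thus $\m$ is $\omega$-divisible if and only if $\ba(\m)$ is.

A \emph{filling} of $\m$ of type $\ba$ labels the terms of its segments by $1,\dots,h$, strictly increasing along each segment, so that the terms labelled $j$ have sum $a_j$. Equal segments are regarded as distinct here. The filling which labels each $j$-th term by $j$ is the only one whose type has degrees $\lambda(\m)$.

Suppose that $\m$ is $\omega$-divisible. Through an adapted lift, $\omega$ permutes its segments, with orbits of size $o(\rho)t(\rho)$. We denote by $N^\omega(\m,\ba)$ the number of invariant fillings of type $\ba$.

\section{Parity sheaves and quiver Schur algebras}\label{sec:geom}
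We fix a support $d$ stable under $\bar\omega$. Up to isomorphism, the graded space $V$ with its automorphism $\sigma$ depends only on $d$, since $\sigma^{o(\rho)}$ is the identity on $V_\rho$.

\subsection{Flag varieties}
For a type $\ba$, let $\Fl_\ba$ be the variety of graded flags $0=V^0\subset\dots\subset V^h=V$ with $\dim V^j/V^{j-1}=a_j$. The pairs $(x,V^\bullet)$ with $xV^j\subset V^{j-1}$ form a vector bundle $\tilde E_\ba$ over $\Fl_\ba$. Let $\cL_\ba$ be the direct image of the constant sheaf $k$ under the proper map $\tilde E_\ba\to E_d$, and let $\Fl_\ba(\m)$ be the fibre over $x_\m$.

All these varieties are products over the orbits $\fo$. We write $R(\ba)$ for the family of the ranks of the factors of $\tilde E_\ba$. If $\ba$ is $\omega$-divisible, then $t_\fo$ divides $R(\ba)_\fo=\sum_{i<j}\sum_{\rho\in\fo}a_i(\rho)a_j(\rho\nu)$.

\begin{lem}\label{lem:count}
The integral cohomology of $\Fl_\ba(\m)$ is even and torsion-free. If $\m$ and $\ba$ are $\omega$-divisible, and $H^*(\Fl_\ba(\m),k)$ is graded by the rule of Definition \ref{def:div}(3), then
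$$\tdim H^*(\Fl_\ba(\m),k)=N^\omega(\m,\ba).$$
\end{lem}
\begin{proof}
We may assume that there is a single orbit $\fo$, allowing zero entries in $\ba$. We use induction on $h$, and project a flag to $V^1\subset\ker x_\m$. Let $m_\Delta$ be the multiplicity of $\Delta$ in $\m$.

The stabiliser of $x_\m$ acts on each graded piece of $\ker x_\m$ through the parabolic subgroup defined by the lengths of the Jordan blocks. Its orbits on the possible $V^1$ are therefore indexed by families $0\le e_\Delta\le m_\Delta$. Such an orbit is an affine bundle over $\prod\mathrm{Gr}(e_\Delta,m_\Delta)$, of rank
$$c=\sum e_\Delta(m_{\Delta'}-e_{\Delta'}),$$
where $\Delta'$ is longer than $\Delta$ and has the same first term. Over this orbit, $\Fl_\ba(\m)$ is a bundle with fibre $\Fl_{(a_2,\dots,a_h)}(\m')$. Here $\m'$ is obtained by removing the first term of $e_\Delta$ copies of each $\Delta$. The orbit is simply connected, so the first assertion follows by induction, using cohomology with compact supports.

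We can now compute $\tdim$ as a trace in characteristic $0$. Only the $\sigma$-stable families $(e_\Delta)$ contribute. Each contributes the trace for $\m'$, multiplied by
$$\zeta^c\prod_{\Delta\bmod\sigma}\begin{bmatrix}m_\Delta\\ e_\Delta\end{bmatrix}_{\zeta^{o}}.$$
The root of unity $\zeta^o$ has order $t$, and $t$ divides $m_\Delta$. So the Gaussian binomial coefficient is $\binom{m_\Delta/t}{e_\Delta/t}$ if $t$ divides $e_\Delta$, and is $0$ otherwise. In the non-zero terms, $\zeta^c=1$ and $\m'$ is $\omega$-divisible. The same recursion counts invariant fillings: one first chooses the orbits of segments which receive the label $1$.
\end{proof}

The stabilisers of the $x_\m$ are connected, and their reductive quotients are products of general linear groups. Hence \cite[\S2]{JMW} applies, and by the lemma each $\cL_\ba$ is a sum of even shifts of sheaves $\cE(\n)$.

A nilpotent orbit is determined by the dimensions of the $\ker x^j$. It follows that $\tilde E_{\ba(\n)}$ is a resolution of $\overline{\mathbb O}_\n$. So $\cE(\n)$ exists and occurs once in $\cL_{\ba(\n)}$. Let $\varepsilon_\n$ be an idempotent of multidegree $0$ which cuts it out.

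The order of $\sigma$ is invertible in $k$. If $\n$ is stable under $\bar\omega$, we may therefore take $\varepsilon_\n$ invariant under $\sigma$. This gives the equivariant structure of Definition \ref{def:div}. It is unique up to isomorphism, because the automorphisms of $\cE(\n)$ which are trivial on $\mathbb O_\n$ form a unipotent group.

\subsection{The algebra and its modules}
Put $\cA=\bigoplus_{\ba,\bb}\mathrm{Ext}^*_{\GL_d}(\cL_\ba,\cL_\bb)$. A module $N$ is the sum of its weight spaces $N_\ba$. We consider finite-dimensional modules on which $H^{>0}_{\GL_d}(\mathrm{pt})$ acts nilpotently.

By the Krull--Schmidt theorem, the simple ones are the graded heads $\Sigma(\n)$ of the $\cA\varepsilon_\n$. The dimension of $\Sigma(\n)_\ba$ is the number of shifts of $\cE(\n)$ in $\cL_\ba$. In particular
\begin{equation}\label{eq:tri}
\dim\Sigma(\n)_{\ba(\n)}=1,\qquad \Sigma(\n')_{\ba(\n)}=0\ \text{ unless }\ \mathbb O_{\n'}\subset\overline{\mathbb O}_\n .
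\end{equation}
The stalks at $x_\m$ form a module $\cM(\m)=\bigoplus_\ba H^*(\Fl_\ba(\m),k)$, and
\begin{equation}\label{eq:stalk}
\varepsilon_\n\cM(\m)=H(\m,\n),\qquad[\cM(\m):\Sigma(\n)]=\dim H(\m,\n).
\end{equation}

We now use the notation of the appendix. Write $d=\rho_1+\dots+\rho_r$, take variables $y_1,\dots,y_r$, and give $i$ the colour $\rho_i$. Put $\cQ=\bigoplus_\ba H^*_{\GL_d}(\Fl_\ba,k)$. This is the corresponding sum of rings of partially symmetric polynomials in $y$.

\begin{prop}\label{prop:geomgen}
The algebra $\cA$ acts faithfully on $\cQ$. It is generated by the multiplications, the splits and the merges, with
$$\kappa_{ij}=(y_i-y_j)^{\delta(\rho_j,\rho_i\nu)-\delta(\rho_j,\rho_i)}.$$
\end{prop}
\begin{proof}
This is the description of \cite{SW}. We check it in our generality, which includes loops. Let $\mathbb C^\times$ scale $E_d$, with parameter $\hbar$. Let $\cA_\hbar$ be the convolution algebra of the varieties $\tilde E_\bb\times_{E_d}\tilde E_\ba$, in $\GL_d\times\mathbb C^\times$-equivariant Borel--Moore homology with coefficients in $\mathbb Z$. These varieties are stratified by vector bundles over the orbits in $\Fl_\bb\times\Fl_\ba$. Hence $\cA_\hbar$ is free over the equivariant cohomology of a point, and $\cA=\cA_\hbar\otimes_{\mathbb Z[\hbar]}k$ \cite[\S8.6]{CG}.

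The algebra $\cA_\hbar$ acts on the homology of the zero fibres $\Fl_\ba$, faithfully by the localisation theorem. Put $N_{ij}=y_i-y_j+\hbar$ if $\rho_j=\rho_i\nu$, and $N_{ij}=1$ otherwise. The correspondences which forget one step of a flag act, up to sign, as the splits and merges for these $N_{ij}$.

The algebra also acts on the homology of the $\tilde E_\ba$, which has the same underlying polynomial module. The zero section intertwines the two actions, and is multiplication by the Euler class $e_\alpha=\prod_{\alpha(i)<\alpha(j)}N_{ij}$. So for $T\in\cA_\hbar$, the entries $e_\beta T(\beta,\alpha)/e_\alpha$ also form the matrix of an endomorphism. By \eqref{eq:pole} they have no pole along any $N_{ij}$. This gives condition (V), and Theorem \ref{thm:gen} applies.
\end{proof}

\subsection{Two gradings}
Let $B_\fo$ be the $k$-group scheme of substitutions $y\mapsto uy+b$ with $b^{t_\fo}=0$, applied to all the variables with colour in $\fo$. Put
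$$\Gamma=\langle\sigma\rangle\times\prod_\fo B_\fo .$$
The translations form an infinitesimal unipotent normal subgroup $\Gamma_u$, and $\Gamma/\Gamma_u$ is diagonalisable. So the simple $\Gamma$-modules are characters. The group $\Gamma$ acts on $\cQ$, with $\sigma$ acting by pull-back.

\begin{lem}\label{lem:Gamma}
The group $\Gamma$ normalises $\cA\subset\End(\cQ)$. If $\m$ is $\omega$-divisible, it acts compatibly on $\cM(\m)$. The scalings act on the part of multidegree $(2j_\fo)$ of $\cM(\m)_\ba$ with weights $j_\fo-R(\ba)_\fo$.
\end{lem}
\begin{proof}
The automorphism $\sigma$ acts on all the varieties. The module $\cQ_\ba$ is the equivariant costalk of $\cL_\ba$ at $0$, in which the polynomial $1$ has multidegree $2R(\ba)$. This gives the assertions on scalings.

The central torus $Z=\prod_\fo\mathbb C^\times$ of $\GL_d$ acts trivially on all the varieties. Let $C\subset\GL_d$ be a subgroup containing $Z$. Pull-back along the multiplication $C\times Z\to C$ gives a coaction of $H^*_Z(\mathrm{pt})=k[(b_\fo)]$ on $C$-equivariant cohomology and on the $C$-equivariant $\mathrm{Ext}$ groups of the $\cL_\ba$. It is compatible with products and with restriction. On $\cQ$ it is $y\mapsto y+b$. Taking $C=\GL_d$ shows that the translations normalise $\cA$.

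Now take $C=\prod_\Delta\GL_{m_\Delta}(\mathbb C)$, inside the stabiliser of $x_\m$. The translations act compatibly on the $\cA$-module $\bigoplus_\ba H^*_C(\Fl_\ba(\m),k)$. By Lemma \ref{lem:count}, its quotient by the augmentation ideal of $H^*_C(\mathrm{pt})$ is $\cM(\m)$. This ideal is generated by the non-leading coefficients of the characteristic polynomials of the factors of $C$. It is stable under $\Gamma_u$, since $(T-b)^{m_\Delta}=T^{m_\Delta}$ when $b^t=0$ and the power $t$ of $\ell$ divides $m_\Delta$.
\end{proof}

A point $z$ of $\mathrm{Spec}\,k[A'']$ is a character of $A''$. We define two homomorphisms from this group scheme to $\Gamma$, by
$$y\mapsto z(\zeta_\fo)\,y\qquad\text{and}\qquad 1+y\mapsto z(\zeta_\fo)(1+y).$$
The second lands in $\Gamma$ because $(z(\zeta_\fo)-1)^{t_\fo}=0$. Together with $\sigma$, they define two $A$-gradings on any $\Gamma$-module, which we call \emph{linear} and \emph{multiplicative}.

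The two homomorphisms agree modulo $\Gamma_u$. Hence \emph{the two gradings of a finite-dimensional $\Gamma$-module have pieces of the same dimensions}. For $\omega$-divisible $\ba$, the linear grading of $\cM(\m)_\ba$ is the one of Lemma \ref{lem:count}. From now on, $\cA$ and $\cM(\m)$ carry the multiplicative grading.

\begin{prop}\label{prop:geom}
The module $\Sigma(\n)$ admits a grading if and only if $\n$ is $\omega$-divisible. Normalise it so that $\Sigma(\n)_{\ba(\n)}$ has degree $1$. Then, for $\omega$-divisible $\m$ and $\ba$,
$$N^\omega(\m,\ba)=\sum_{\n\ \omega\text{-divisible}}P^\omega_{\m\n}\,\tdim\Sigma(\n)_\ba .$$
\end{prop}
\begin{proof}
Suppose that $\Sigma(\n)$ is graded. Then $\n$ is stable under $\bar\omega$, and $\Sigma(\n)_{\ba(\n)}$ is a graded line. Consider the $e=a_j(\rho)$ variables of colour $\rho$ in the $j$-th block of $\ba(\n)$. The $i$-th elementary symmetric function of the $1+y$ has $A''$-degree $\zeta_\rho^i$, and acts on this line by $\binom ei$. So $(1+T)^e\in k[T]$ is a polynomial in $T^{t(\rho)}$, and $t(\rho)$ divides $e$. Hence $\n$ is $\omega$-divisible.

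Next, let $N$ be a simple $\Gamma$-equivariant $\cA$-module. We claim that its composition factors lie in a single $\sigma$-orbit. Choose a simple submodule, and let $N'$ be the largest submodule whose composition factors lie in its $\sigma$-orbit. It is stable under $\sigma$. It is stable under the scalings, since simple modules are gradable. Let $g$ be the universal point of $\Gamma_u$, over the local ring $R=k[\Gamma_u]$. Since $g$ is the identity modulo the maximal ideal, $g(N'\otimes R)$ is an $\cA$-submodule of $N\otimes R$ filtered by copies of $N'$. Its image in $(N/N')\otimes R$ is zero, by maximality of $N'$. Thus $N'$ is $\Gamma$-stable and $N'=N$, which proves the claim.

Let $\n$ be $\omega$-divisible. The module $\Sigma(\n)$ occurs once in the equivariant module $\cM(\n)$. By the claim, it is itself an equivariant composition factor. So it has a $\Gamma$-action, and in particular a grading. We twist this action to make it trivial on the line $\Sigma(\n)_{\ba(\n)}=\varepsilon_\n\Sigma(\n)$.

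If a simple equivariant module $N$ has $\Sigma(\n)$ as a composition factor, then $\Hom_\cA(\Sigma(\n),N)\ne0$ by the claim. This $\Gamma$-module contains a character $\chi$, and so $N\cong\Sigma(\n)\otimes\chi$.

Take an equivariant composition series of $\cM(\m)$, and list the characters $\chi$ for which $\Sigma(\n)\otimes\chi$ occurs. The idempotent $\varepsilon_\n$ is invariant under $\sigma$ and the scalings. By \eqref{eq:stalk}, the number of $\chi$ in the list with linear degree $a$ is $\dim H(\m,\n)_a$. The linear and multiplicative degrees of a character coincide. Hence $\Sigma(\n)\langle a\rangle$ occurs $\dim H(\m,\n)_a$ times in the graded module $\cM(\m)$.

By Lemma \ref{lem:gr}, the other graded composition factors contribute $0$ to $\tdim\cM(\m)_\ba$. This number is the same for both gradings, so it is $N^\omega(\m,\ba)$ by Lemma \ref{lem:count}.
\end{proof}

\begin{lem}\label{lem:limit}
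Suppose that $q\equiv1\bmod\ell$. Then the multiplications act by scalars on each $\Sigma(\n)_\ba$. If $\n$ is $\omega$-divisible, the $A''$-grading of $\Sigma(\n)$ is concentrated in degree $1$.
\end{lem}
\begin{proof}
Here $\tilde E_\ba$ is the cotangent bundle of $\Fl_\ba$, and its map to $E_d$ is semismall. So the $\cL_\ba[\dim\tilde E_\ba]$ are perverse, and their $\mathrm{Ext}$ algebra is non-negatively graded. Its positive part contains the polynomials without constant term, and kills the simple modules. This proves the first assertion.

A homogeneous multiplication of $A''$-degree other than $1$ therefore acts by $0$. The splits and merges have degree $1$, since $\kappa_{ij}=1$. So each $A''$-homogeneous piece of $\Sigma(\n)$ is a submodule.
\end{proof}

\section{Whittaker models and the Schur algebra of a block}\label{sec:whit}

\subsection{Gelfand--Graev representations}
Let $P$ be an upper standard parabolic subgroup with Levi factor $M$, and $\bar P$ its opposite. Let $W_M$ be the $\cO$-representation of $M$ compactly induced from the generic character of $\bar U\cap M$ defined by $\psi$. We use the following results.
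\begin{itemize}
\item[(W1)] The blocks of $\mathrm{Rep}_\cO(M)$ are indexed by inertial supercuspidal supports modulo $\ell$. The centre of a block is reduced and $\ell$-torsion-free, and its $k$-points are the supercuspidal supports. The component of $W_M$ in the block is finitely generated and projective, and its endomorphism ring is this centre \cite{He1,He2}. For projectivity see also \cite{DHKM}.
\item[(W2)] The functor $i_{\bar P}$ is left adjoint to $r_P$, with unit given by the open cell \cite{Da}.
\item[(W3)] Integration over the unipotent radical, on the open cell, gives an isomorphism $r_PW_G\cong W_M$. This is \cite[Theorem 2.2]{BH}, an application of the geometric lemma which is valid over $\cO$. Conjugating by the permutation matrix $w$ which reverses the order of the blocks, we also get $r_{\bar P}W_G\cong W_M$.
\item[(W4)] For $u\in\cO[\cW_F]$, the coefficients of the characteristic polynomial of $u$ on the Langlands parameter define elements of the centre of each block \cite{HM}.
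\end{itemize}
The representation $W_M$ is $\omega$-graded by the determinant of the support. The adjunctions respect gradings. The two isomorphisms of (W3) are homogeneous, of degrees $1$ and $\omega(\det w)$. An element $z$ of the centre has degree $a$ if and only if $z(\pi\otimes\omega)=a\,z(\pi)$ for all irreducible $\ell$-adic $\pi$.

Fix a support $d=\rho_1+\dots+\rho_r$ of degree $n$, stable under $\bar\omega$. Let $W$ be the component of $W_G$ in its block. In this section the colour of $i$ is the inertial class of $\rho_i$. A type $\bc$ in the sense of the appendix then determines a standard Levi subgroup $M$ and a block of $M$. Let $\cZ_\bc$ be the centre of this block, and $W_\bc$ the image under $i_{\bar P}$ of the component of $W_M$ in it. Put
$$\cS=\End_G\Big(\bigoplus_\bc W_\bc\Big)^{\mathrm{op}},\qquad D(V)=\bigoplus_\bc D_\bc(V),\qquad D_\bc(V)=\Hom_G(W_\bc,V).$$
By (W2), $D_\bc(V)$ is the corresponding component of $\Hom_M(W_M,r_PV)$, and the $W_\bc$ are finitely generated and projective. We have $i_{\bar P}W_M\cong\ind_{\bar U}^G\psi_\lambda$, and every irreducible representation has a model of some type. So $D$ is exact, and gives a bijection from the irreducible $k$-representations in the block to the simple $\cS\otimes k$-modules.

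By (W1)--(W3), the $\cZ_\bc$-modules $\Hom(W_\bc,W)$ and $\Hom(W,W_\bc)$ are free of rank one. We denote by $s_\bc$ and $\mu_\bc$ the generators given by (W3).

Suppose that $\bc'$ is obtained from $\bc$ by joining two consecutive blocks, of sizes $n_1,n_2$. We apply the same construction inside the Levi subgroup of $\bc'$ and induce. This gives maps $W_\bc\to W_{\bc'}$ and $W_{\bc'}\to W_\bc$, of degrees $1$ and $\omega(-1)^{n_1n_2}$. We call the resulting operators $D_{\bc'}\to D_\bc$ and $D_\bc\to D_{\bc'}$ the \emph{Whittaker split} and the \emph{Whittaker merge}. By adjunction, the composites of these maps with $s_{\bc'}$ and $\mu_{\bc'}$ are again generators. So they equal $s_\bc$ and $\mu_\bc$, up to units of $\cZ_\bc$.

The algebra $\cS$ is $A$-graded, and so is $D(V)$ when $V$ is $\omega$-graded. Let $V$ be a $k$-representation of finite length with supercuspidal support $d$, or a lattice with such a reduction. Then $D(V)=\bigoplus_\ba D_\ba(V)$, according to the maximal ideals of the $\cZ_\bc$, where $\ba$ runs over the types of $d$.

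If $\ba$ is stable under $\bar\omega$, then $D_\ba(V)$ is a graded summand. Indeed, its idempotent lies in a finite commutative graded $\cO$-algebra, and is invariant under $\omega'$. Modulo the maximal ideal of $\cO$ it has $A''$-degree $1$, since it equals its $|A''|$-th power. Idempotents lift uniquely, so it has degree $1$.

\subsection{The polynomial representation}
For each colour $c$ we choose a lift $\tilde\rho_c$ of an element of $c$, so that the set of the inertial classes of the $\tilde\rho_c$ is stable under $\omega'$. This is possible by Lemma \ref{lem:sc}(3): a generator of the stabiliser of $c$ in $\langle\bar\omega\rangle$, multiplied by a suitable unramified character, fixes the elements of $c$.

Let $\Lambda=\cO[X_1^{\pm1},\dots,X_r^{\pm1}]$, and let $\cP=\bigoplus\cP_\bc$ be as in the appendix. A point $x\in(\bar K^\times)^r$ defines cuspidal representations $\pi_i=\tilde\rho_{c(i)}\chi_i$, where $\chi_i$ is unramified and $\chi_i(\varpi)^{f(\rho_i)}=x_i$. A flag $\alpha$ of type $\bc$ distributes them among the blocks of $M$, and defines a cuspidal support at which $\cZ_\bc$ can be evaluated.

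\begin{lem}\label{lem:centre}
Evaluation defines a surjection $\cZ_\bc\to\cP_\bc$. Moreover, fix a block of $M$ and a colour, with invariant $t$. There is $\xi\in A''$ of order $t$ such that, for all $i$, the $i$-th elementary symmetric function of the corresponding variables is the image of an element of $A''$-degree $\xi^i$.
\end{lem}
\begin{proof}
An element of $\cZ_\bc$ gives a Laurent polynomial over $K$ with the required symmetry. Its values at all integral points are integral, so its coefficients lie in $\cO$.

Let $\ind_{\cW_E}^{\cW_F}\tilde\tau$ be the parameter of $\tilde\rho_c$, and let $w\in\cW_E$. The group $I^{(\ell)}$ acts on our parameters through a finite group of order prime to $\ell$, whose group algebra over $\cO$ is a product of matrix algebras. So there is $u\in\cO[I^{(\ell)}]w$ which acts as an idempotent of rank one on the parameter of $\tilde\rho_c$, and as $0$ on those of the other colours.

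By (W4), the coefficient of $T^i$ in $\det(1+Tu)$ is central, and it has $A''$-degree $\omega''(w)^i$. Suppose that the image of $w$ in $F^\times$ has valuation $\pm f$, where $f$ is the residue degree of $E/F$. Then this coefficient evaluates to the $i$-th elementary symmetric function of the $X^{\pm1}$. This proves surjectivity. The elements of valuation $f$ generate $\cW_E$, and $A''$ is a cyclic $\ell$-group. So $\xi=\omega''(w)$ has order $t$ for one of them.
\end{proof}

Put $N_{ij}=X_i-q^{f(\rho_i)}X_j$ if $i\ne j$ have the same colour, and $N_{ij}=1$ otherwise. Thus $N_{ij}(x)=0$ means $\pi_j\cong\pi_i\nu$.

\begin{prop}\label{prop:poly}
The surjection $D(W)=\bigoplus\cZ_\bc s_\bc\to\cP$ makes $\cP$ an $\cS$-module. Let $S$ be the image of $\cS$ in $\End(\cP)$.
\begin{enumerate}
\item For every irreducible $k$-representation $L$ in the block, $\cS$ acts on $D(L)$ through $S$.
\item Up to multiplication by units, the Whittaker splits and merges act on $\cP$ as the splits and merges for the $N_{ij}$.
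\item Together with the multiplications they generate $S$, and $S\otimes k$ acts faithfully on $\cP\otimes k$.
\end{enumerate}
\end{prop}
\begin{proof}
Call $x$ general if the $\pi_i$ lie on distinct lines. Then $V_x=\pi_1\times\dots\times\pi_r$ is irreducible and generic. Choose a surjection $v:W\otimes\bar K\to V_x$.

The $\bc$-component of $r_PV_x$ is a sum of irreducible generic representations $\tau_\alpha$ with distinct cuspidal supports, indexed by the flags of type $\bc$. So $D_\bc(V_x)$ is a sum of lines. Under (W2), $v\circ s_\bc$ corresponds to $r_P(v)$, which is surjective. Its components $v_\alpha$ on these lines are therefore non-zero, and $v\circ s_\bc\circ z=\sum_\alpha z_\alpha(x)v_\alpha$ for $z\in\cZ_\bc$.

Hence the kernel of $D(W)\to\cP$ is the intersection of the kernels of the maps $D(v)$, and is a submodule. In the basis $(v_\alpha)$, an element $T\in\cS$ acts by the matrix $T(\beta,\alpha)(x)$. It is linear over $\Lambda^\fS$, which is the image of the centre.

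(1) The representation $L$ is a subquotient of the reduction of a lattice in $V_x$, for some general integral $x$. The annihilator of $\cP$ kills $D(V_x)$. It kills $D(L)$ by exactness.

(2) The assertion on splits follows from the transitivity of the $s_\bc$. By the same transitivity, it suffices to treat the merge $\mu_\bc$ for a type $\bc$ with two blocks. Its matrix entries $m_\alpha$ are defined by $v_\alpha\circ\mu_\bc=m_\alpha(x)v$.

Write $V_x=i_P\tau_\alpha$, and let $v$ be adjoint to a map $e:W_M\to\tau_\alpha$. Since the unit in (W2) is given by the open cell, $v_\alpha=J\circ i_{\bar P}(e)$, where $J:i_{\bar P}\tau_\alpha\to i_P\tau_\alpha$ is the standard intertwining operator. Thus
$$J\circ\big(i_{\bar P}(e)\circ\mu_\bc\big)=m_\alpha(x)\,v .$$
By (W3) and Frobenius reciprocity, we can choose $e$ regular and nowhere zero on the whole family of induced representations $\tau_\alpha$, parametrised by the $\chi_i$. Then $v$ and $i_{\bar P}(e)\circ\mu_\bc$ are also regular and nowhere zero. Their transposes are Whittaker functionals, which agree with the Jacquet integrals up to invertible regular functions.

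Up to such a function, $m_\alpha$ is therefore the inverse of Shahidi's local coefficient. This is a product of Rankin--Selberg $\gamma$-factors \cite{Sh}. By \cite{JPSS}, $L(s,\pi_i\times\pi_j^\vee)$ is $(1-q^{-fs}x_i/x_j)^{-1}$ for equal colours, with $f=f(\rho_i)$, and is $1$ otherwise. We obtain
$$m_\alpha=\gamma\cdot(\text{a monomial})\cdot\prod_{\alpha(i)<\alpha(j)}\kappa_{ij},\qquad\gamma\in K^\times .$$
The order of $i$ and $j$ is read off in rank one, where $J:\pi\nu\times\pi\to\pi\times\pi\nu$ kills the generic constituent.

By \eqref{eq:pole} we have $\gamma\in\cO$. Suppose that $\gamma$ is not a unit. Then, by (1), every $s_\bc\circ z\circ\mu_\bc$ acts by $0$ on every $D(L)$. Take for $L$ an irreducible product of supercuspidal $k$-representations in general position, and a surjection $v:W\to L$. We have $v\circ s_\bc\neq0$, because $r_P(v)$ is surjective. Since $D(L)$ is simple, there is an element $z\circ\mu_\bc$ of $\Hom(W,W_\bc)$ with $v\circ s_\bc\circ z\circ\mu_\bc\neq0$. This is a contradiction.

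(3) By (2) and Lemma \ref{lem:centre}, $S$ contains the multiplications, splits and merges. It remains to check condition (V) of Theorem \ref{thm:gen}.

For any $\bc$, the entry $m_\alpha$ of $\mu_\bc$ is a unit times $\prod_{\alpha(i)<\alpha(j)}\kappa_{ij}$, by transitivity. Let $T:\cP_\bc\to\cP_{\bc'}$ lie in $S$. Since $\mu_\bc$ generates $\Hom(W,W_\bc)$, for every $z'\in\cP_{\bc'}$ there is $z\in\cP_\bc$ such that
$$\sum_\beta m_\beta\, z'_\beta\, T(\beta,\alpha)=m_\alpha z_\alpha\quad\text{for all }\alpha .$$
Reduce modulo a prime $N_{ij}$, and take $\alpha$ with $\alpha(i)<\alpha(j)$. The right side vanishes. The $z'$ separate the flags $\beta$ modulo $N_{ij}$, so each $m_\beta T(\beta,\alpha)$ vanishes. If $\beta(i)\geq\beta(j)$, then $m_\beta$ does not vanish. This is (V).
\end{proof}

\subsection{Comparison of the two algebras}
\begin{prop}\label{prop:comp}
There is a bijection $\n\mapsto L(\n)$ from the multisegments of support $d$ to the irreducible $k$-representations with supercuspidal support $d$, such that $D_\ba(L(\n))\cong\Sigma(\n)_\ba$ for all $\ba$. Suppose that $\n$ is $\omega$-divisible and that $L(\n)$ is $\omega$-graded, with $D_{\ba(\n)}(L(\n))$ in degree $1$. Then $\tdim D_\ba(L(\n))=\tdim\Sigma(\n)_\ba$ for all $\omega$-divisible $\ba$.
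\end{prop}
\begin{proof}
By Lemma \ref{lem:sc}(1), the elements $\rho$ of one inertial class correspond bijectively to the values $X(\rho)\in k^\times$ of the coordinate. We complete $\cP\otimes k$ at the maximal ideal of $\Lambda^\fS\otimes k$ given by $d$. The substitution
$$X_i=X(\rho_i)(1+y_i)$$
identifies the result with the completion of $\cQ$. In these coordinates, the kernel $\kappa_{ij}$ of Proposition \ref{prop:poly} is a unit times the kernel of Proposition \ref{prop:geomgen}. The product of these units in a merge is symmetric in each block, so it is a multiplication operator.

The completions of $S\otimes k$ and of $\cA$ thus act faithfully on the same module, and have the same generators. So they are equal. With Proposition \ref{prop:poly}(1), this gives the bijection.

The family of the $V_x$ is stable under $\omega'$. Twisting by $\omega'$ permutes the colours and multiplies the $X_i$ by constants. So $\cP$ and $S$ inherit the $A'$-grading, and on the completion it is the one given by $\sigma^*$.

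Suppose that $q\not\equiv1\bmod\ell$. Then $\omega''$ is unramified, so the family is stable under $\omega''$ as well, and $X_i$ has $A''$-degree $\zeta_{\rho_i}$. Hence the whole $A$-grading of $S\otimes k$ corresponds to the multiplicative grading of $\cA$. We conclude by the uniqueness in Lemma \ref{lem:gr}.

Suppose that $q\equiv1\bmod\ell$. The same argument identifies the $A'$-gradings. By Lemma \ref{lem:limit}, it remains to show that the $A''$-grading of $D(L(\n))$ is concentrated in degree $1$. By that lemma, $\cZ_\bc$ acts by scalars on each $D_\ba(L(\n))$. So its homogeneous elements of $A''$-degree other than $1$ act by $0$.

If $D_\bc(L(\n))\neq0$, apply this to the central element $-1$ of a factor $\GL_{n_1}(F)$ of $M$. It acts invertibly, so $\omega''(-1)^{n_1}=1$. Hence all the Whittaker merges which act non-trivially have $A''$-degree $1$, as do the splits. By Proposition \ref{prop:poly}(3), each $A''$-homogeneous piece of the simple module $D(L(\n))$ is a submodule.
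\end{proof}

\section{Multiplicities}\label{sec:mult}

\subsection{The group $\GL_n(F)$}
\begin{proof}[Proof of Theorem \ref{thm:GL}]
We take $\omega=1$. The Jacquet modules of $Z(\Delta)$ are obtained by cutting $\Delta$ into consecutive pieces, and $Z(\Delta)$ is generic if and only if $\Delta$ has length $1$ \cite[\S\S7--9]{MS}. The geometric lemma and the heredity of Whittaker models give
$$\dim D_\ba(I(\m))=N^1(\m,\ba).$$
Summed over the types with given degrees, this number is symmetric in the degrees. As the $I(\m)$ form a basis, the order of the parts of $\lambda(\m)$ plays no role in the definition of $Z(\m)$.

By Lemma \ref{lem:count}, the modules $D(I(\m))$ and $\cM(\m)$ have weight spaces of the same dimensions. By \eqref{eq:tri}, these dimensions determine the composition multiplicities. So \eqref{eq:stalk} and Proposition \ref{prop:comp} give $[I(\m):L(\n)]=\dim H(\m,\n)$. In particular $L(\n)$ occurs in $I(\n)$. It has a model of type $\lambda(\n)$ by \eqref{eq:tri}, so $L(\n)=Z(\n)$.
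\end{proof}

\subsection{The group $\SL_n(F)$}
We first compute the twisted dimensions for an adapted lift. Inducing a lattice of $\tilde I_\omega(\m)_1$ to $G$ gives a graded lattice in $\tilde I_\omega(\m)$. Let $\bar I_\omega(\m)$ be its reduction.

\begin{lem}\label{lem:lift}
If $\m$ and $\ba$ are $\omega$-divisible, then $\tdim D_\ba(\bar I_\omega(\m))=N^\omega(\m,\ba)$.
\end{lem}
\begin{proof}
The terms of an adapted lift are pairwise distinct. So $D(\tilde I_\omega(\m))$ is a sum of lines indexed by the fillings of $\m$, on which the centres act by distinct characters. Let $\Omega$ be the operator which is multiplication by $a$ in degree $a$. We must compute its trace on the lines of type $\ba$. It permutes the lines according to twisting, so only invariant fillings contribute. We show that its eigenvalue on each of them is $1$.

Suppose that an invariant filling $\alpha'$ is obtained from an invariant filling $\alpha$ by joining two consecutive labels. The line of $\alpha'$ is spanned by a surjection from a Gelfand--Graev representation onto an irreducible representation. The Whittaker split applies a Jacquet functor to this surjection, so the image has a non-zero component on the line of $\alpha$. The split commutes with $\Omega$. Hence $\alpha$ and $\alpha'$ have the same eigenvalue.

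The $\omega$-orbits of terms form a poset, which is a disjoint union of chains. Every invariant filling refines to a linear extension of this poset. Two linear extensions are connected by transpositions of adjacent incomparable elements, and the two sides of such a transposition have a common coarsening. So all invariant fillings have the same eigenvalue. It is $1$ for the filling of type $\ba(\m)$, by our normalisation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:SL}]
(1) Suppose that $\n$ is $\omega$-divisible. The space $D_{\ba(\n)}(\bar I_\omega(\n))$ is a line. The graded composition factor which carries this line is not isomorphic to a non-trivial shift of itself. By Lemma \ref{lem:gr} it is irreducible, so it is $Z(\n)$.

Conversely, suppose that $Z(\n)$ is $\omega$-graded. Then $Z(\n)\otimes\bar\omega\cong Z(\n)$, so $\n$ is stable under $\bar\omega$. The central elements of $A''$-degree other than $1$ vanish on the graded line $D_{\ba(\n)}(Z(\n))$. By Lemma \ref{lem:centre}, for each entry $a_j$ of $\ba(\n)$ and each colour $c$, the polynomial
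$$\prod_{\rho\in c}\big(1+X(\rho)T\big)^{a_j(\rho)}\in k[T]$$
is a polynomial in $T^t$, hence a $t$-th power. The $X(\rho)$ are distinct, so $t$ divides every $a_j(\rho)$. Thus $\n$ is $\omega$-divisible.

The subgroup $F^\times G'$ is normal of finite index in $G$. So the restriction of $Z(\n)$ to it is semisimple, with conjugate constituents, and these remain irreducible on $G'$. The space of models of type $\lambda(\n)$ of $Z(\n)$ is a line. Hence exactly one constituent $Z(\n)^\flat$ has such a model, and the restriction is multiplicity-free.

Let $N\subset F^\times$ be the determinant of the stabiliser of $Z(\n)^\flat$. The group $F^\times/N$ permutes the constituents simply transitively. So $Z(\n)$ admits an $\omega$-grading if and only if $\omega|_N=1$. This identifies $X(\n)$ with the dual of $F^\times/N$.

(2) Let $p_{\m\n}(a)$ be the multiplicity of $Z(\n)\langle a\rangle$ in the graded representation $\bar I_\omega(\m)$. It is the multiplicity of $Z(\n)_1$ in $r_\ell\,\tilde I_\omega(\m)_a$. By (1), Lemmas \ref{lem:gr} and \ref{lem:lift}, and Proposition \ref{prop:comp}, we have for all $\omega$-divisible $\ba$
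$$N^\omega(\m,\ba)=\sum_{\n\ \omega\text{-divisible}}\Big(\sum_a a\,p_{\m\n}(a)\Big)\tdim\Sigma(\n)_\ba .$$
Compare this with Proposition \ref{prop:geom}. The matrix $(\tdim\Sigma(\n)_{\ba(\n')})$, indexed by $\omega$-divisible multisegments, is unitriangular by \eqref{eq:tri}. Therefore
\begin{equation}\label{eq:main}
\sum_a a\,p_{\m\n}(a)=P^\omega_{\m\n}=\sum_a a\dim H(\m,\n)_a .
\end{equation}
A lift adapted to $\omega$ is adapted to each power $\omega^i$. The data for $\omega^i$ may be taken to be $\sigma^i$ and the $\zeta_\fo^i$, and all the gradings are then pushed forward along $a\mapsto a^i$. So \eqref{eq:main} for $\omega^i$ gives $\sum_a a^ip_{\m\n}(a)=\sum_a a^i\dim H(\m,\n)_a$ for all $i$. Fourier inversion on the cyclic group $A$ proves (2).

(3) For an $\omega$-graded $k$-representation $V$ of finite length, put $[V]^\omega=\sum_a a\,[V_a|_{G'}]$. We have $[V\langle b\rangle]^\omega=b\,[V]^\omega$. Lemma \ref{lem:gr} and \eqref{eq:main} give
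$$[\bar I_\omega(\m)]^\omega=\sum_\n P^\omega_{\m\n}\,[Z(\n)]^\omega .$$
Since $Z(\n)^\flat\subset Z(\n)_1$, we also have
$$[Z(\n)]^\omega=\sum_{b\in F^\times/N}\omega(b)\,[g_bZ(\n)^\flat],\qquad\det g_b=b.$$
The average of these classes over $\omega\in X(\n)$ is $[Z(\n)^\flat]$. Inverting $P^\omega$ gives the formula.
\end{proof}

\appendix
\section{A generation theorem}
The method of this appendix is a parabolic version of the description of Hecke algebras by poles and zeros, due to Ginzburg, Kapranov and Vasserot \cite{GKV}. The basis is modelled on that of \cite{SW}.

Let $R$ be a noetherian factorial ring, and let $\Lambda$ be $R[x_1,\dots,x_r]$ or $R[x_1^{\pm1},\dots,x_r^{\pm1}]$. The indices are coloured, and $\fS$ is the group of colour-preserving permutations. A \emph{flag} is a surjection $\alpha:\{1,\dots,r\}\to\{1,\dots,h\}$. Its fibres are its \emph{blocks}, and its $\fS$-orbit is its \emph{type}.

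For a type $\bc$, let $\cP_\bc$ be the ring of $\fS$-equivariant families $(f_\alpha)_{\alpha\in\bc}$ of elements of $\Lambda$. It is isomorphic to $\Lambda^{\fS_\alpha}$. Put $\cP=\bigoplus_\bc\cP_\bc$. A $\Lambda^\fS$-linear endomorphism $T$ of $\cP$ has a unique equivariant matrix over $\mathrm{Frac}\,\Lambda$, with $(Tf)_\beta=\sum_\alpha T(\beta,\alpha)f_\alpha$.

Let $(N_{ij})_{i\neq j}$ be an equivariant family in $\Lambda$, each member being $1$ or a prime. We assume that these primes are pairwise non-associate, and not associate to any $x_u-x_v$. Put $\kappa_{ij}=N_{ij}/(x_i-x_j)$ if $i,j$ have the same colour, and $\kappa_{ij}=N_{ij}$ otherwise.

The \emph{multiplications} are those by elements of the $\cP_\bc$. Let $\alpha\mapsto\bar\alpha$ join two given consecutive blocks, and send $\bc$ to $\bc'$. The \emph{split} $\cP_{\bc'}\to\cP_\bc$ and the \emph{merge} $\cP_\bc\to\cP_{\bc'}$ are
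$$f\mapsto(f_{\bar\alpha})_\alpha,\qquad f\mapsto\Big(\sum_{\bar\alpha=\beta}f_\alpha\prod_{\alpha(i)<\alpha(j),\ \beta(i)=\beta(j)}\kappa_{ij}\Big)_\beta .$$
The merge takes values in $\cP_{\bc'}$, since it is a divided difference operator composed with a multiplication.

\begin{thm}\label{thm:gen}
Let $S\subset\End_{\Lambda^\fS}(\cP)$ be a subalgebra containing the multiplications, splits and merges. Assume:
\begin{itemize}
\item[\rm(V)] for $T\in S$ and $N_{ij}\ne1$, the entry $T(\beta,\alpha)$ vanishes along $N_{ij}$ whenever $\alpha(i)<\alpha(j)$ and $\beta(i)\geq\beta(j)$.
\end{itemize}
Then these operators generate $S$. If $R\to k$ is a homomorphism under which no $N_{ij}$ becomes zero, then $S\otimes_Rk$ acts faithfully on $\cP\otimes_Rk$.
\end{thm}
\begin{proof}
Let $J(\beta,\alpha)$ be the set of pairs $(i,j)$ with $\alpha(i)<\alpha(j)$ and $\beta(i)\geq\beta(j)$. Put $\kappa(\beta,\alpha)=\prod_{J(\beta,\alpha)}\kappa_{ij}$. The \emph{length} of $(\beta,\alpha)$ is the number of pairs of equal colour in $J(\beta,\alpha)$.

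\emph{Step 1: poles.} Extend $T$ linearly to $\Lambda\otimes_{\Lambda^\fS}\cP_\bc$. For an index $v$ and a label $j$, this ring contains the family $F^{v,j}$ whose value at $\alpha$ is $\prod(x_u-x_v)$, over the $u$ of the colour of $v$ with $\alpha(u)=j$.

The product $\prod_v\prod_{j<\alpha(v)}F^{v,j}$ vanishes at every flag of type $\bc$ other than $\alpha$. Applying $T$ to it gives
\begin{equation}\label{eq:pole}
T(\beta,\alpha)\prod_{\substack{\alpha(u)<\alpha(v)\\ \text{equal colours}}}(x_u-x_v)\in\Lambda .
\end{equation}
This holds for every $\Lambda^\fS$-linear $T$.

Now let $T\in S$ map $\cP_\bc$ to $\cP_{\bc'}$, and let $(\beta,\alpha)$ have maximal length in the support of its matrix. Suppose that $i,j$ have the same colour, with $\alpha(i)<\alpha(j)$ and $\beta(i)<\beta(j)$. Let $\alpha'$ be $\alpha$ with the values at $i$ and $j$ exchanged. This exchange strictly lowers the number of pairs of equal colour which are strictly ordered in the same way by both flags. So $(\beta,\alpha')$ has greater length, and $T(\beta,\alpha')=0$.

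Every flag $\alpha''\ne\alpha,\alpha'$ of type $\bc$ differs from $\alpha$ at some $v\notin\{i,j\}$. The family $F^{v,\alpha''(v)}$ vanishes at $\alpha''$, and its value at $\alpha$ is prime to $x_i-x_j$. Applying $T$ to the product of these families shows that $T(\beta,\alpha)$ has no pole along $x_i-x_j$. With \eqref{eq:pole} and (V), we obtain
\begin{equation}\label{eq:lead}
T(\beta,\alpha)=g\,\kappa(\beta,\alpha),\qquad g\in\Lambda^{\fS_\beta\cap\fS_\alpha}.
\end{equation}

\emph{Step 2: an operator with given leading term.} Given $(\beta,\alpha)$ and $g$ as in \eqref{eq:lead}, we define $b(\beta,\alpha;g)$ as the following composite.
\begin{itemize}
\item Split $\alpha$ into the non-empty sets $\alpha^{-1}(u)\cap\beta^{-1}(v)$, ordered lexicographically by $(u,v)$, and multiply by $g$.
\item Reorder these sets lexicographically by $(v,u)$, along a reduced word. Each transposition of adjacent sets is a merge followed by a split.
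\item Merge the sets into the blocks of $\beta$.
\end{itemize}
An entry of this operator at $(\beta',\alpha)$ is a sum over paths of flags from $\alpha$ to $\beta'$. Say that a merge in a path \emph{meets} $(i,j)$ if $i,j$ have the same colour, $i$ is in its left block and $j$ is in its right block. The total number of meetings depends only on the types, and equals the length $l$ of $(\beta,\alpha)$. Each pair of equal colour in $J(\beta',\alpha)$ must be met. So $(\beta',\alpha)$ has length at most $l$. If equality holds, every pair which is met lies in $J(\beta',\alpha)$ and is met only once.

Suppose that equality holds, and that some transposition in the path does not exchange its two blocks. It then meets a pair $(i,j)$ and leaves $i$ strictly before $j$. Since this pair lies in $J(\beta',\alpha)$, it must be met again, which is impossible. So every transposition exchanges its blocks. Then $(\beta',\alpha)$ is conjugate to $(\beta,\alpha)$, and it determines the path.

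Thus $b(\beta,\alpha;g)$ has the entry $g\,\kappa(\beta,\alpha)$ at $(\beta,\alpha)$. Outside the orbit of $(\beta,\alpha)$, it is supported in smaller length.

\emph{Step 3: conclusion.} Subtracting $b(\beta,\alpha;g)$ from $T$ removes one orbit of maximal length from the support and adds no other. By induction, $S$ is spanned by the $b(\beta,\alpha;g)$, where $(\beta,\alpha)$ runs over representatives of the orbits. This proves the first assertion.

The invariants of Young subgroups commute with base change, and the $\kappa(\beta,\alpha)$ remain non-zero over $k$. Suppose that a sum of such operators acts by $0$ on $\cP\otimes k$. If some $g$ had a non-zero image over $k$, one of maximal length would give a non-zero matrix entry. So all the $g$ vanish over $k$, and the sum is $0$ in $S\otimes k$.
\end{proof}

\begin{thebibliography}{DHKM}
\bibitem[BH]{BH} C.J. Bushnell; G. Henniart, \emph{Generalized Whittaker models and the Bernstein center}. Amer. J. Math. 125 (2003).
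\bibitem[CG]{CG} N. Chriss; V. Ginzburg, \emph{Representation theory and complex geometry}. Birkh\"auser, 1997.
\bibitem[CHT]{CHT} L. Clozel; M. Harris; R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}. Publ. Math. IH\'ES 108 (2008).
\bibitem[CLL]{CLL} P. Cui; T. Lanard; H. Lu, \emph{Modulo $\ell$ distinction problems}. Compos. Math. 160 (2024).
\bibitem[Cu1]{Cu1} P. Cui, \emph{Modulo $\ell$-representations of $p$-adic groups $\SL_n(F)$}. arXiv:1912.13473.
\bibitem[Cu2]{Cu2} P. Cui, \emph{Category decomposition of $\mathrm{Rep}_k(\SL_n(F))$}. arXiv:2110.03670.
\bibitem[Cu3]{Cu3} P. Cui, \emph{$\ell$-modular blocks of $\mathrm{Rep}_k(\SL_n(F))$}. arXiv:2312.05954.
\bibitem[Da]{Da} J.-F. Dat, \emph{Finitude pour les repr\'esentations lisses de groupes $p$-adiques}. J. Inst. Math. Jussieu 8 (2009).
\bibitem[DHKM]{DHKM} J.-F. Dat; D. Helm; R. Kurinczuk; G. Moss, \emph{Local Langlands in families: the banal case}. Preprint, 2024.
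\bibitem[GKV]{GKV} V. Ginzburg; M. Kapranov; E. Vasserot, \emph{Residue construction of Hecke algebras}. Adv. Math. 128 (1997).
\bibitem[He1]{He1} D. Helm, \emph{The Bernstein center of the category of smooth $W(k)[\GL_n(F)]$-modules}. Forum Math. Sigma 4 (2016).
\bibitem[He2]{He2} D. Helm, \emph{Whittaker models and the integral Bernstein center for $\GL_n$}. Duke Math. J. 165 (2016).
\bibitem[HM]{HM} D. Helm; G. Moss, \emph{Converse theorems and the local Langlands correspondence in families}. Invent. Math. 214 (2018).
\bibitem[HV]{HV} G. Henniart; M.-F. Vign\'eras, \emph{Representations of $\SL_2(F)$}. arXiv:2404.11188.
\bibitem[JMW]{JMW} D. Juteau; C. Mautner; G. Williamson, \emph{Parity sheaves}. J. Amer. Math. Soc. 27 (2014).
\bibitem[JPSS]{JPSS} H. Jacquet; I. Piatetski-Shapiro; J. Shalika, \emph{Rankin--Selberg convolutions}. Amer. J. Math. 105 (1983).
\bibitem[KT]{KT} A. Kleshchev; P.H. Tiep, \emph{Representations of finite special linear groups in non-defining characteristic}. Adv. Math. 220 (2009).
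\bibitem[Lu]{Lu} G. Lusztig, \emph{Canonical bases arising from quantized enveloping algebras}. J. Amer. Math. Soc. 3 (1990).
\bibitem[Ma]{Ma} R. Maksimau, \emph{Canonical basis, KLR algebras and parity sheaves}. J. Algebra 422 (2015).
\bibitem[MiSt]{MiSt} V. Miemietz; C. Stroppel, \emph{Affine quiver Schur algebras and $p$-adic $\GL_n$}. Selecta Math. 25 (2019).
\bibitem[MS]{MS} A. M\'inguez; V. S\'echerre, \emph{Repr\'esentations lisses modulo $\ell$ de $\GL_m(D)$}. Duke Math. J. 163 (2014).
\bibitem[Sh]{Sh} F. Shahidi, \emph{Fourier transforms of intertwining operators and Plancherel measures for $\GL(n)$}. Amer. J. Math. 106 (1984).
\bibitem[So]{So} M. Solleveld, \emph{Graded Hecke algebras, constructible sheaves and the $p$-adic Kazhdan--Lusztig conjecture}. arXiv:2106.03196.
\bibitem[SW]{SW} C. Stroppel; B. Webster, \emph{Quiver Schur algebras and $q$-Fock space}. arXiv:1110.1115.
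\bibitem[V1]{V1} M.-F. Vign\'eras, \emph{Induced $R$-representations of $p$-adic reductive groups}. Selecta Math. 4 (1998).
\bibitem[V2]{V2} M.-F. Vign\'eras, \emph{Correspondance de Langlands semi-simple pour $\GL(n,F)$ modulo $\ell\neq p$}. Invent. Math. 144 (2001).
\bibitem[V3]{V3} M.-F. Vign\'eras, \emph{Schur algebras of reductive $p$-adic groups, I}. Duke Math. J. 116 (2003).
\bibitem[Wi]{Wi} G. Williamson, \emph{On an analogue of the James conjecture}. Represent. Theory 18 (2014).
\bibitem[Ze]{Ze} A.V. Zelevinsky, \emph{The $p$-adic analogue of the Kazhdan--Lusztig conjecture}. Funktsional. Anal. i Prilozhen. 15 (1981).
\end{thebibliography}
\end{document}
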